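\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=24cm,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Disc}{Disc}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

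\begin{document}

\title[Elliptic matrices with restricted entries]{Elliptic matrices with restricted entries modulo large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $\cS\subseteq\F_p$ be any set with at least two elements. We study the characteristic polynomials of the $n\times n$ matrices with entries in $\cS$, assuming only that $n\ge(\log p)^{50}$. We prove that the proportion of these matrices with an irreducible characteristic polynomial is
\[
\frac1n\Bigl(1+O\bigl(p^{-1}+n^{-1/200}\bigr)\Bigr).
\]
We also count the primitive matrices, determine the distribution of the factorisation type, and show that all but the first $\sqrt n$ coefficients are jointly equidistributed.

Fouvry, Shparlinski and Xi asked for such a count when $n\ge3$ and the entries lie in a short segment. In large dimension our result covers all segments, down to $\{0,1\}$.
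\end{abstract}

\keywords{Characteristic polynomial, irreducible polynomial, random matrix, entropy}
\subjclass[2020]{11T06, 11L40, 15B33, 60B20}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Set-up}
Let $p$ be a prime and let $\cS\subseteq\F_p$ be a set of cardinality $N\ge2$. We write $M_n(\cS)$ for the set of $n\times n$ matrices with entries in $\cS$, and $f_A=\det(T-A)$. To a complex function $K$ on the monic polynomials of degree $n$ in $\F_p[T]$ we attach the average
\[
\fS(K)=\frac1{N^{n^2}}\sum_{A\in M_n(\cS)}K(f_A).
\]

When $n=2$, $\cS=\{1,\ldots,N\}$ and $K(f)$ is the Legendre symbol of $\Disc(f)$, this is a short character sum. Ganguly and Rajan~\cite{GR} observed that it exhibits cancellation for $N>p^{1/4+\varepsilon}$. Fouvry, Shparlinski and Xi~\cite{FSX} reached $N>p^{1/8+\varepsilon}$ by a variant of the Burgess method. They also raised the problem of detecting irreducibility for $n\ge3$, where the discriminant no longer suffices, see~\cite[Section~5]{FSX}.

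For bounded $N$ and large $n$ the question belongs to random matrix theory. Over a fixed finite field, Luh, Meehan and Nguyen~\cite{LMN} and Eberhard~\cite{Eb} determined the distribution of the factors of $f_A$ of small degree. The rank has also been studied modulo very large primes,~see, for example,~\cite{FJSS}. These methods expose one row at a time. A row carries entropy $n\log N$, while a polynomial of degree $n$ needs $n\log p$. They therefore see only a small part of $f_A$, and do not detect irreducibility.

The aim of this paper is to estimate $\fS(K)$ for general $K$, for every $N\ge2$, and for primes far larger than any power of $n$. From now on we assume that
\begin{equation}\label{eq:cond}
n\ge(\log p)^{50}.
\end{equation}
In this range $f_A$ need not be equidistributed. For instance, if $\cS=\{0,1\}$ the trace takes at most $n+1$ values. Moreover, $f_A$ is slightly biased modulo polynomials of small degree, even when $\cS=\F_p$. Our first result says that these are the only obstructions.

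Put $d=\lfloor n^{9/20}\rfloor$. A {\it cell\/} is the set of monic polynomials of degree $n$ with prescribed coefficients of $T^{n-1},\ldots,T^{n-d}$ and a prescribed residue modulo some monic $M$ with $\deg M\le d$. We call $K$ {\it balanced\/} if $|K|\le1$ and the mean of $K$ over every cell is at most $2^{-d}$ in absolute value. All implied constants below are absolute.

\begin{theorem}\label{thm:main}
Assume~\eqref{eq:cond}. For every $\cS\subseteq\F_p$ with at least two elements and every balanced function $K$, we have
\[
\fS(K)\ll n^{-1/10}.
\]
\end{theorem}

In the applications, balance follows from the Riemann Hypothesis for curves. The simplest example is the $n$-dimensional form of the character sum above.

\begin{corollary}\label{cor:disc}
If $p$ is odd and satisfies~\eqref{eq:cond}, then
\[
\sum_{A\in M_n(\cS)}\Bigl(\frac{\Disc(f_A)}p\Bigr)\ll N^{n^2}n^{-1/10}.
\]
\end{corollary}

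\subsection{Counting elliptic and primitive matrices over $\F_p$}
As in~\cite{GR}, we call $A$ {\it elliptic\/} if $f_A$ is irreducible, and {\it primitive\/} if $A$ has order $p^n-1$ in $\GL_n(\F_p)$. Let $\cI_n(\cS,p)$ and $\cP_n(\cS,p)$ be the sets of elliptic and of primitive matrices in $M_n(\cS)$.

\begin{theorem}\label{thm:count}
Assume~\eqref{eq:cond}. For every $\cS\subseteq\F_p$ of cardinality $N\ge2$, we have
\begin{align*}
\sharp\cI_n(\cS,p)&=\frac{N^{n^2}}n\Bigl(1+O\bigl(p^{-1}+n^{-1/200}\bigr)\Bigr),\\
\sharp\cP_n(\cS,p)&=\frac{\varphi(p^n-1)}{p^n-1}\cdot\frac{N^{n^2}}n\Bigl(1+O\bigl(p^{-1}+n^{-1/200}\bigr)\Bigr).
\end{align*}
\end{theorem}

\begin{remark}
The term $p^{-1}$ is already needed for $\cS=\F_p$, by the formula of Reiner~\cite{Re}. Taking $\cS=\{1,\ldots,N\}$, we obtain the asymptotic formula sought in~\cite[Section~5]{FSX}, as $p\to\infty$, uniformly for $2\le N\le p$ and $n\ge(\log p)^{50}$. The case of fixed $n$ is not treated here.
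\end{remark}

\subsection{Further applications}
The {\it type\/} of a polynomial is the multiset of the degrees of its irreducible factors, counted with multiplicity.

\begin{theorem}\label{thm:TV}
Assume~\eqref{eq:cond}. Let $A$ be chosen uniformly from $M_n(\cS)$, and $f$ uniformly from the monic polynomials of degree $n$ over $\F_p$. Each of the following pairs of distributions is at total variation distance $O(p^{-1}+n^{-1/10})$:
\begin{itemize}
\item[(i)] the type of $f_A$ and the type of $f$;
\item[(ii)] the vector of coefficients of $T^j$, $0\le j\le n-\sqrt n$, in $f_A$ and in $f$.
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{thm:main} has two halves. First we show that conjugation by a random matrix fixing a few coordinates gives $A$ almost full entropy. The reason is that a column of $A$ is a combination of basis vectors, and addition increases entropy. Then we amplify $\fS(K)$ by varying the entries in the fixed coordinates. The amplified sum is large only on a set which is too small to be visited often by a variable of such high entropy.

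\section{Preliminaries}

\subsection{Notation}
The notations $U=O(V)$ and $U\ll V$ are equivalent. We may assume that $n$ is large. We put
\[
L=\log p\le n^{1/50},\qquad \ell=\lceil n^{1/7}\rceil,\qquad \gamma=c_0/L,\qquad h=\lfloor c_1n/L^2\rfloor,
\]
where $c_0$, and then $c_1$, are sufficiently small positive absolute constants. Thus $h\gg n^{24/25}$. We also write $\alpha=2/3+\gamma$ and $q=1/\alpha$.

The letter $P$ denotes a monic irreducible polynomial, and $|M|=p^{\deg M}$. We use $\mu,\Lambda,\varphi$ for the usual arithmetic functions, on integers or on polynomials. Let $R_z$ be the indicator function of the polynomials with no factor $P$ of degree at most $z$. Uniformly in $p$, we have
\[
\sum_{\deg P\le z}|P|^{-1}\le1+\log z,\qquad \Pi_z:=\prod_{\deg P\le z}(1-|P|^{-1})\asymp z^{-1}.
\]

A vector or matrix is called {\it random\/} if its entries are independent and uniformly distributed in $\cS$. It is called {\it uniform\/} if the same holds with $\F_p$ in place of $\cS$. We often use Odlyzko's observation: if the coordinates of a vector are independent and have no atom larger than $1-\kappa$, then it lies in a given affine subspace of codimension $j$ with probability at most $(1-\kappa)^j$.

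Norms of functions on a finite vector space refer to the uniform probability measure. If $X$ takes values in such a space $\Omega$, its {\it deficiency\/} given $Y$ is
\[
\bD(X\mid Y)=\log\sharp\Omega-\bH(X\mid Y)\ge0,
\]
where $\bH$ is the Shannon entropy. Conditioning on a further variable $\sigma$ increases $\bD$ by an amount between $0$ and $\bH(\sigma)$. We also recall Gibbs's inequality
\begin{equation}\label{eq:Gibbs}
\E\log F(X,Y)\le\bD(X\mid Y)+\log\E F(U,Y),
\end{equation}
where $F\ge0$ and $U$ is uniform in $\Omega$ and independent of $Y$.

\subsection{Matrix pencils}
For a matrix of size $m$ we write
\begin{equation}\label{eq:border}
A=\begin{pmatrix}a&v\\u&A_1\end{pmatrix},\qquad f_A=(T-a)f_{A_1}-v\adj(T-A_1)u.
\end{equation}
Let $U(A)$ be the space of rows annihilating all the vectors $A^ie_1$, $i\ge0$, and put $\fc(A)=\dim U(A)$. The elements of $U(A)$ are the rows $(0,\xi)$ with $\xi A_1^iu=0$ for all $i\ge 0$. In particular, $\fc(A)$ does not depend on the first row.

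Passing to a basis which starts with $u,A_1u,\ldots$, we see the following. The cofactors of the first row of $T-A$ span the multiples, of degree less than $m$, of a polynomial of degree $\fc(A)$. The map $v\mapsto v\adj(T-A_1)u$ has a kernel of dimension $\fc(A)$.

If $d_1\ge d_2\ge\ldots$ are the degrees of the invariant factors of $A$, then $d_1\ge m-\fc(A)$. Hence the centraliser of $A$ has dimension
\begin{equation}\label{eq:cent}
\sum_i(2i-1)d_i\le m+2\fc(A)^2.
\end{equation}

\begin{lemma}\label{lm:pencil}
Fix the last $n-s$ rows of $A\in M_n(\F_p)$. There exist a monic polynomial $\Gamma$, positive integers $n_1,\ldots,n_s$ with sum $n-\deg\Gamma$, and a polynomial matrix $W$ with columns $W_1,\ldots,W_s$, with the following properties.
\begin{itemize}
\item The column $W_i$ has degree $n_i-1$ and is annihilated by the last $n-s$ rows of $T-A$.
\item The $n_1+\cdots+n_s$ coefficient vectors of the $W_i$ are linearly independent.
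\item If $y_i$ is the $i$-th row of $(T-A)W$, then $f_A=\Gamma\det(y_1,\ldots,y_s)$, for every choice of the first $s$ rows of $A$.
\end{itemize}
\end{lemma}

\begin{proof}
The last $n-s$ rows of $T-A$ form a pencil whose leading coefficient has full rank. Its Kronecker form~\cite[Chapter~XII]{Ga} thus consists of a square block with determinant $\Gamma$ and of $s$ blocks of sizes $(n_i-1)\times n_i$. The $i$-th of these has kernel spanned by $(1,T,\ldots,T^{n_i-1})^t$, and becomes unimodular when its first column is deleted. Let $W_i$ be this kernel vector in the original coordinates. Unimodular column operations give the formula for $f_A$ up to a non-zero constant, which we absorb into $W_1$.
\end{proof}

\subsection{Characters and the pure sieve}
Let $M\in\F_Q[T]$ be monic. Identify two monic polynomials coprime to $M$ if they agree modulo $M$ and in the $d$ coefficients following the leading one. The classes form a group of order $\varphi(M)Q^d$, whose characters are the {\it Hayes characters\/} modulo $M$. By Weil's theorem, see~\cite[Chapter~5]{EH}, the $L$-function of a non-trivial Hayes character $\omega$ is a polynomial of degree at most $\deg M+d$, with inverse roots of modulus at most $Q^{1/2}$. In particular,
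\begin{equation}\label{eq:Weil}
\Bigl|\sum_{\deg F=j}\Lambda(F)\omega(F)\Bigr|\le(\deg M+d)Q^{j/2}.
\end{equation}

Next, suppose that finitely many events $E_i$ satisfy $\PP(\bigcap_{i\in I}E_i)=(1+O(\varepsilon))\prod_{i\in I}g_i$ whenever $\sharp I\le r$, where $0\le g_i\le1$. With $G=\sum g_i$, the Bonferroni inequalities give
\begin{equation}\label{eq:Brun}
\PP(\text{no $E_i$ occurs})=\prod_i(1-g_i)+O\bigl(G^r/r!+\varepsilon e^G\bigr).
\end{equation}

\subsection{Young's inequality with noise}
By a theorem of Fournier~\cite{Fo}, Young's inequality is nearly sharp only for functions close to cosets of subgroups. We adapt his argument. An additional noise term excludes the trivial subgroup, and allows us to lower the exponent from $3/2$ to $q$.

\begin{lemma}\label{lm:Young}
Let the law of $\zeta\in\F_p^m$ be a mixture of laws of vectors $g\xi$. Here $g\in\GL_m(\F_p)$, the coordinates of $\xi$ are independent, and all but at most $b$ of them have no atom larger than $19/20$. If $x,y$ are uniform and $x,y,\zeta$ are independent, then
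\begin{equation}\label{eq:Young}
\E F(x)G(y)H(x+y+\zeta)\le2^b\|F\|_q\|G\|_q\|H\|_q
\end{equation}
for all $F,G,H\ge0$. If instead $X,Y$ have an arbitrary joint distribution with $\zeta$, then
\begin{equation}\label{eq:YoungEnt}
\alpha\bigl(\bD(X)+\bD(Y)+\bD(X+Y+\zeta)\bigr)\le\bD(X,Y\mid\zeta)+b.
\end{equation}
\end{lemma}

\begin{proof}
To deduce~\eqref{eq:YoungEnt}, take $F,G,H$ to be the $\alpha$-th powers of the densities of $X$, $Y$, $X+Y+\zeta$, and apply~\eqref{eq:Gibbs}. This is the duality of~\cite{CC}.

By linearity and a change of basis we may suppose that $\zeta=\xi$. Treating one coordinate at a time, we may also suppose that $m=1$. Write $J(F,G,H)$ for the left side of~\eqref{eq:Young}. For all real functions, the usual Young inequality gives
\begin{equation}\label{eq:Young0}
|J(F,G,H)|\le\|F\|_{3/2}\|G\|_{3/2}\|H\|_{3/2}\le p^{3\gamma}\|F\|_q\|G\|_q\|H\|_q.
\end{equation}
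As $p^{3\gamma}=e^{3c_0}\le2$, only the case $b=0$ remains.

Suppose that the three norms equal $1$ and that $J(F,G,H)>1$. The functions $f_1=F^q$, $f_2=G^q$, $f_3=H^q$ are probability densities, so they are bounded by $p$. Hence
\[
Q_1=f_1(x)f_2(y),\qquad Q_2=f_2(y)f_3(x+y+\xi),\qquad Q_3=f_1(x)f_3(x+y+\xi)
\]
have mean $1$ and satisfy $\E(Q_1Q_2Q_3)^{1/3}\ge e^{-3c_0}$. H\"older's inequality gives $\E(Q_iQ_j)^{1/2}\ge e^{-5c_0}$. Therefore $\E|Q_i-Q_j|\le\varepsilon$, where $\varepsilon\to0$ as $c_0\to0$. If $X,Y$ have densities $f_1,f_2$ and are independent of $\xi$, this reads
\begin{equation}\label{eq:near}
\E\|f_1-f_3(\cdot+Y+\xi)\|_1\le\varepsilon,\qquad \E\|f_2-f_3(\cdot+X+\xi)\|_1\le\varepsilon.
\end{equation}

The function $\tau(t)=\|f_3-f_3(\cdot+t)\|_1$ is even and subadditive. For independent copies $Y',\xi'$, the first inequality in~\eqref{eq:near} gives
\[
\E\tau(Y-Y')\le2\varepsilon,\qquad \E\tau(\xi-\xi')\le2\varepsilon.
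\]
Suppose that $\tau(t)\le1$. By the second inequality, $Y$ and $Y+t$ are at total variation distance at most $1/2+\varepsilon$. So with positive probability both $\tau(Y-Y')$ and $\tau(Y+t-Y')$ are at most $\sqrt\varepsilon$, and then $\tau(t)\le2\sqrt\varepsilon$. It follows that $\{t:\tau(t)\le1\}$ is a subgroup. It is non-trivial, since $\PP(\xi\ne\xi')\ge1/20$. Thus $\tau\le2\sqrt\varepsilon$ on all of $\F_p$, and $\|f_i-1\|_1\le3\sqrt\varepsilon$ for each $i$.

Write $F=\E F+F_0$, and similarly for $G$ and $H$. Since $|F-1|^q\le|f_1-1|$, the largest of $\|F_0\|_q$, $\|G_0\|_q$, $\|H_0\|_q$ is a number $\eta$ which tends to $0$ with $c_0$. We use the convexity inequality
\[
(\E F)^2+(q-1)\|F_0\|_q^2\le\|F\|_q^2\qquad(1<q\le2),
\]
see~\cite{RX}. The variables $x,y,x+y+\xi$ are pairwise independent, so~\eqref{eq:Young0} yields
\[
J(F,G,H)=\E F\,\E G\,\E H+J(F_0,G_0,H_0)\le1-\tfrac12(q-1)\eta^2+2\eta^3\le1,
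\]
a contradiction.
\end{proof}

\subsection{Counting invariant subspaces}
Let $A$ have size $m$, and let $\pi$ be the projection which deletes the first two coordinates. A subspace $V\subseteq\F_p^m$ is {\it closed\/} if $\pi AV\subseteq\pi V$. Put
\[
\vartheta(V)=\sum_{z\in V}\prod_{i=1}^m|\widehat\cS(z_i)|,\qquad \widehat\cS(t)=\frac1N\sum_{a\in\cS}\mathbf e_p(at),
\]
where $\mathbf e_p$ is the standard additive character. If $\dim V=j$, Fourier inversion shows that a random row restricts to any given linear form on $V$ with probability
\begin{equation}\label{eq:restrict}
p^{-j}(1+\varepsilon),\qquad|\varepsilon|\le\vartheta(V)-1.
\end{equation}
Call $V$ {\it good\/} if $\vartheta(V)\le1+p^{-3h}$ and $\pi$ is injective on $V$. Call $A$ {\it regular\/} if all its closed subspaces of dimension at most $h$ are good. This property does not involve the first two rows.

The next proof compares $\cS$ with a more concentrated distribution, in the spirit of Kahn, Koml\'os and Szemer\'edi~\cite{KKS}.

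\begin{lemma}\label{lm:regular}
For $n/3\le m\le n$, a random matrix of size $m$ is regular with probability $1-O(p^{-h})$.
\end{lemma}

\begin{proof}
Let $\nu$ be the compound Poisson law on $\F_p$ with $\widehat\nu=\exp(-(1-|\widehat\cS|^2)/8)$. Its atoms are at most $1-e^{-1/8}/16<19/20$, and $|\widehat\cS|\le\widehat\nu^{\,4}$. For an $m\times j$ matrix $Z$, where $1\le j\le h$, put
\[
\vartheta_r(Z)=\sum_{t\in\F_p^j}\prod_{i=1}^m\widehat\nu((Zt)_i)^r\ge1.
\]
Suppose that the columns of $Z$ form a basis of $V$. Let $\xi$ be a row with law $\nu^m$, and let $F$ be the density of $\xi Z$. Let $\zeta$ be distributed as the contribution to $\xi Z$ of $j$ linearly independent rows of $Z$. Then Fourier expansion, \eqref{eq:Young} and H\"older's inequality give
\begin{equation}\label{eq:theta}
\vartheta(V)\le\vartheta_4(Z)\le\E F(x)F(y)F(x+y+\zeta)\le\|F\|_q^3\le\|F\|_2^{6(1-\alpha)}=\vartheta_2(Z)^{1-3\gamma}.
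\end{equation}

Let $m'=\lceil(1-3\gamma)m\rceil$, and let $\Xi$ be an $m'\times m$ matrix with independent entries of law $\nu*\nu$. Each row lies in the span of its predecessors with conditional probability at most $(19/20)^{m-m'}$. For uniform $Z$ we therefore have
\[
\E\vartheta_2(Z)^{m'}=p^{jm'}\PP(\Xi Z=0)=\E p^{j(m'-\rk\Xi)}\le\bigl(1+p^j(19/20)^{m-m'}\bigr)^{m'}\le1+p^{-10h},
\]
if $c_1$ is small enough. By~\eqref{eq:theta}, the mean of $\vartheta(V)^m-1$ over all subspaces of dimension $j$ is $O(p^{-10h})$.

If $\vartheta(V)>1+p^{-3h}$, then $\vartheta(V)^m\le2p^{3h}(\vartheta(V)^m-1)$. Otherwise $\vartheta(V)^m\le2$. Moreover, $\pi$ fails to be injective on a proportion $O(p^{j+2-m})$ of the subspaces. Hence
\[
\sum_{V\text{ not good}}\vartheta(V)^m\ll p^{j(m-j)-7h}.
\]
There are at most $p^{j^2}$ linear maps $V\to\pi V$. By~\eqref{eq:restrict}, a given $V$ is thus closed with probability at most $p^{j^2}(p^{-j}\vartheta(V))^{m-2}$. The expected number of closed subspaces of dimension $j$ which are not good is therefore $O(p^{2j-7h})$, and we sum over $j$.
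\end{proof}

\begin{lemma}\label{lm:gcd}
Let $A$ be random of size $m$, with $n/2\le m\le n$. Then
\[
\PP(\fc(A)\ge j)\ll p^{-j}+2^{-h/3}\qquad(1\le j\le h/2).
\]
In particular, $\PP(\fc(A)\ne0)\ll1/p$ and $\E\fc(A)^2\ll1$.
\end{lemma}

\begin{proof}
Let $E(A)$ be the event that the characteristic polynomial of $A$ on $U(A)$ has a factor $P$ with $\deg P>h/2$. In the notation~\eqref{eq:border}, the left kernel of $P(A_1)$ then contains a non-zero invariant subspace orthogonal to $u$.

If this kernel has dimension $\deg P$, all of it is orthogonal to $u$. Given $A_1$, this occurs for some $P$ with probability at most $m2^{-h/2}$. If the dimension is larger, the kernel contains a non-zero row annihilating $A_1^ie_1$ for $i<\deg P$, hence for all $i$. Then $E(A_1)$ holds. By induction on the size, $\PP(E(A))\le n^22^{-h/2}$.

Suppose that $\fc(A)\ge j$ and $E(A)$ fails. Then $A_1^t$ has an invariant subspace orthogonal to $u$, of some dimension $i\in[j,h]$. This subspace is good if $A_1^t$ is regular. By~\eqref{eq:restrict}, the expected number of such good subspaces is
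\[
\ll p^{i(m-1-i)}p^{i^2}p^{-im}=p^{-i}.
\]
We sum over $i$ and use Lemma~\ref{lm:regular}.
\end{proof}

\subsection{Sifting characteristic polynomials}
Put $z_0=\lfloor h/(50\log n)\rfloor$.

\begin{lemma}\label{lm:sieve}
Let $A$ be random of size $n$.
\begin{itemize}
\item[(i)] Outside an event of probability $O(1/p)$, the last $n-1$ rows are such that, conditionally on them,
\[
\PP(f_A\equiv a\bmod M)=\frac{1+O(p^{-3h})}{|M|}
\]
for all $a$ and all monic $M$ with $\deg M\le h/2$.
\item[(ii)] Let $A'$ be obtained from $A$ by resampling the first $\ell$ entries of the second row. Then for $d\le z\le z_0$ we have
\[
\E R_z(f_A)R_z(f_{A'})\ll z^{-2}\log n.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:regular}, we may fix the last $n-2$ rows so that $A$ is regular. Apply Lemma~\ref{lm:pencil} with $s=2$. The coefficient vectors of $W_i$ span a closed subspace, and $\pi$ kills the leading one. Hence $n_1,n_2>h$.

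Let $\deg M\le h/2$. As $\theta_1,\theta_2$ run over the linear forms on $\F_p[T]/(M)$, the vectors $\theta_1(W_1)+\theta_2(W_2)$ form a closed subspace of dimension $2\deg M$. By~\eqref{eq:restrict}, the pair $y_1$ is equidistributed modulo $M$, with relative error at most $p^{-3h}$. If $\fc(A)=0$, then $\Gamma=1$ and the coordinates of $y_2$ are coprime. With Lemma~\ref{lm:gcd}, this proves~(i).

For~(ii), note that $R_z(f_A)=0$ if $0<\fc(A)\le z$. The events $\fc(A)>z$, $\fc(A')>z$ and $A=A'$ have probability $O(n^{-10})$. We may therefore fix distinct second rows with $\fc(A)=\fc(A')=0$. Then $\Delta=\det(y_2,y_2')\ne0$. Indeed, otherwise $y_2'$ is a constant multiple of $y_2$. The constant is $1$ because $f_A$ and $f_{A'}$ are monic, and the two rows would coincide.

The condition $P\mid f_Af_{A'}$ is a condition on $y_1$ modulo $P$. Its density is $1-(1-|P|^{-1})^2$ if $P\nmid\Delta$, and $|P|^{-1}$ otherwise. Now~\eqref{eq:Brun} with $r=\lceil20\log n\rceil$ bounds the conditional expectation by
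\[
\Pi_z^2\prod_{P\mid\Delta}(1-|P|^{-1})^{-1}+O(n^{-10})\ll z^{-2}\log n,
\]
since $\deg\Delta\le n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:disc}}

\subsection{The entropy of a random conjugate}
The following estimate is the heart of the argument. Its proof uses a hierarchy of relative entropies, a device familiar from the propagation of chaos, compare~\cite{La}.

\begin{lemma}\label{lm:entropy}
There is an integer $k\in[2\ell,3\ell]$ with the following property. If $A$ is random of size $n$ and $g$ is an independent uniform element of $1_k\oplus\GL_{n-k}(\F_p)$, then
\[
\bD(gAg^{-1})\ll\ell^2L^2.
\]
\end{lemma}

\begin{proof}
Take a random matrix $A$ of size $m$, random columns $u_1,\ldots,u_k$, random rows $v_1,\ldots,v_k$ and a uniform $g\in\GL_m(\F_p)$, all independent. Define
\[
\Sigma=(gAg^{-1},gu_1,\ldots,gu_k,v_1g^{-1},\ldots,v_kg^{-1}),\qquad F(t,k)=\bD(\Sigma),
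\]
where $t=m+k$. We consider $n/2\le t<n$ and $0\le k\le n/10$. For a further random pair $(u,v)$, put
\[
z=(gu,vg^{-1}),\qquad x_a=(ge_a,e_a^tg^{-1})\quad(a=1,2).
\]
These three variables lie in $\F_p^{2m}$. By the chain rule,
\begin{equation}\label{eq:Dz}
\bD(z\mid\Sigma)=F(t+1,k+1)-F(t,k).
\end{equation}

\underline{Step 1: Basis vectors.}
We claim that for $j=1,2$,
\begin{equation}\label{eq:Dx}
\bD(x_1,\ldots,x_j\mid\Sigma)=F(t,k+j)-F(t,k)+O((k+1)L).
\end{equation}
The tuple $x=(x_1,\ldots,x_j)$ is uniform among the biorthogonal systems, so $\bD(x)=O(L)$. Given $x$, the matrix $g$ is uniform in a left coset of $1_j\oplus\GL_{m-j}(\F_p)$. After a change of basis depending only on $x$, the variable $\Sigma$ thus splits into two independent parts. One consists of $j^2+2jk$ entries. The other is a copy of $\Sigma$ with parameters $(m-j,k+j)$. Hence $\bD(\Sigma,x)=F(t,k+j)+O((k+1)L)$, which proves~\eqref{eq:Dx}.

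\underline{Step 2: The gain from addition.}
Let $\sigma\in\cS^4$ consist of the first two coordinates of $u$ and of $v$. Write $z_\sigma$ for $z$ with these coordinates prescribed. Fix a permutation of $\cS$ without fixed points, and apply it to each coordinate of $\sigma$ to obtain $\sigma'$. Then
\[
z_\sigma=x_1'+x_2'+z_{\sigma'},
\]
where $x_a'$ is obtained from $x_a$ by multiplying its two halves by non-zero scalars depending on $\sigma$.

The remaining coordinates of $(u,v)$ are independent of $(g,\Sigma)$. So, conditionally on $\Sigma$, the law of $z_{\sigma'}$ satisfies the hypothesis of Lemma~\ref{lm:Young} with $b=4$. By~\eqref{eq:YoungEnt} and the symmetry between $x_1$ and $x_2$,
\[
\alpha\bigl(2\bD(x_1\mid\Sigma)+\bD(z_\sigma\mid\Sigma)\bigr)\le\bD(x_1,x_2\mid\Sigma,z_{\sigma'})+4.
\]
We average over $\sigma$, noting that $\sigma'$ is also uniform in $\cS^4$. Since $\bH(\sigma)\le4L$, removing the conditioning on these coordinates gives
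\[
\alpha\bigl(2\bD(x_1\mid\Sigma)+\bD(z\mid\Sigma)\bigr)\le\bD(x_1,x_2\mid\Sigma,z)+O(L).
\]
The pair $(\Sigma,z)$ is a copy of $\Sigma$ with $k+1$ in place of $k$. Inserting~\eqref{eq:Dz} and~\eqref{eq:Dx}, we arrive at
\begin{equation}\label{eq:rec}
(1+\alpha)F(t+1,k+1)-F(t+1,k+3)\le3\alpha F(t,k)-2\alpha F(t,k+1)+O((k+1)L).
\end{equation}

\underline{Step 3: The boundary $k=0$.}
Let $k=0$, and let $A^+$ be the random matrix of size $t+1$ obtained by bordering $A$ with $u$, $v$ and a corner entry $a$, as in~\eqref{eq:border}. By~\eqref{eq:cent} and Lemma~\ref{lm:gcd}, the logarithm of the size of its conjugacy class has mean at least $(t^2+t)L-O(L)$. Therefore
\[
F(t+1,0)\le tL-\bH(f_{A^+})+O(L).
\]
Given $(a,\Sigma,gu)$, the polynomial $f_{A^+}$ is an affine function of $vg^{-1}$ with fibres of size $p^{\fc(A^+)}$. Thus
\[
\bH(f_{A^+})\ge\bH(vg^{-1}\mid\Sigma,gu)-O(L)\ge tL-\bD(z\mid\Sigma)-O(L).
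\]
Together with~\eqref{eq:Dz} and~\eqref{eq:Dx}, this shows that
\begin{equation}\label{eq:bdry}
F(t,0)+F(t+1,0)\le F(t+1,1)+O(L)\le F(t+1,2)+O(L).
\end{equation}

\underline{Step 4: Solving the recursion.}
Put $\lambda=1+1/\ell$ and
\[
\Phi_t=\sum_{0\le k\le n/10}\lambda^{-k}F(t,k),\qquad a_1=(1+\alpha)\lambda-\lambda^3,\qquad a_0=\alpha(3-2\lambda).
\]
Multiply~\eqref{eq:rec} by $\lambda^{-k}$ and sum over $k$. The terms at the upper end are negligible, since $F\le n^2L$. We obtain $a_1\Phi_{t+1}\le a_0\Phi_t+B_t+O(\ell^2L)$, where
\[
B_t=2\alpha\lambda F(t,0)+a_1F(t+1,0)-\lambda^2F(t+1,1)-\lambda F(t+1,2).
\]
As $2\alpha\lambda\le2$ and $a_1\le1$, we see from~\eqref{eq:bdry} that $B_t\le O(L)$. Moreover $a_0\ge1/2$ and
\[
a_1-a_0=3\gamma\ell^{-1}-3\ell^{-2}-\ell^{-3}\ge2\gamma\ell^{-1}.
\]
Hence $\Phi_{t+1}\le(1-2\gamma/\ell)\Phi_t+O(\ell^2L)$. Iterating from $t=\lceil n/2\rceil$, we get $\Phi_n\ll\ell^3L^2$.

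So $F(n,k)\ll\ell^2L^2$ for some $k\in[2\ell,3\ell]$. The matrix in the statement consists of a copy of $\Sigma$ with parameters $(n-k,k)$ and of $k^2$ further entries. Its deficiency is at most $F(n,k)+k^2L$.
\end{proof}

\subsection{Correlations under shifts of small rank}
We now work with uniform matrices. To simplify the notation we write $K(B)$ for $K(f_B)$.

\begin{lemma}\label{lm:corr}
Let $K$ be balanced. Let $C=\sum_{i\le s}X_iY_i$ and $C'=\sum_{i\le s'}X_i'Y_i'$, with $s\ge3$ and $s'\ge1$. Suppose that the columns $X_i,X_i'$, the rows $Y_i,Y_i'$ and the matrix $B\in M_n(\F_p)$ are uniform and independent. Then
\[
\E_{B,C}\bigl|\E_{C'}K(B+C+C')\overline{K(B+C')}\bigr|\le\exp(-\ell^3).
\]
\end{lemma}

\begin{proof}
\underline{Step 1: Reduction to a bilinear form.}
Remove the absolute value by a coefficient of modulus $1$ depending on $(B,C)$. Fix all the variables except $Y_1',Y_1,Y_2,Y_3$. With probability $1-O(p^{3-n})$ the columns $X_1',X_1,X_2,X_3$ are linearly independent, and a conjugation turns them into $e_1,\ldots,e_4$. It then suffices to bound
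\begin{equation}\label{eq:bilinear}
\E\,\beta_1\beta_2K(A),
\end{equation}
where $A$ is uniform, $|\beta_1|,|\beta_2|\le1$, the weight $\beta_1$ does not depend on the first row, and $\beta_2$ does not depend on the next three rows.

Apply Lemma~\ref{lm:pencil} to the last $n-4$ rows. Let $b=\lceil2\ell^3/L\rceil$, so that $p^b=\exp(O(n^{3/7}))$. By Lemma~\ref{lm:gcd} with $\cS=\F_p$, we may assume that $\beta_1$ is supported on $\fc(A)\le b$, with an error $O(\exp(-2\ell^3))$. In particular $\deg\Gamma\le b$.

We may also assume that every $n_i\ge n/5$. Indeed, the leading coefficient of $W_i$ is supported on the first four coordinates. So there are at most $p^{(j-1)n+4}$ candidates for $W_i$ with $n_i=j$. Each is annihilated by the last $n-4$ rows of $T-A$ with probability $p^{-j(n-4)}$. The total over $j<n/5$ is $O(p^{4-n/5})$.

\underline{Step 2: Smoothing the cofactors.}
Fix the last $n-4$ rows. Put $n'=n_1+\cdots+n_4$ and
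\[
\cV=\bigoplus_{i=1}^4\F_p[T]_{\le n_i},\qquad\cW=\bigoplus_{i=1}^4\F_p[T]_{\le n'-n_i},
\]
where the subscripts bound the degrees. The four rows of the determinant in Lemma~\ref{lm:pencil} are independent, and each is uniform on an affine subspace of $\cV$ of dimension $n'$. Let $y$ be the first row, and let $w\in\cW$ be the vector of its cofactors. Then $f_A=\Gamma\,y\cdot w$.

If $\fc(A)\le b$, the map $y\mapsto y\cdot w$ on $\cV$ has rank at least $n-b$, so its kernel has dimension at most $b+4$. The other three rows lie in this kernel. Hence such a value of $w$ has probability at most $p^{3(b+4)-3n'}=p^{3b+16}/\sharp\cW$.

Extend $K$ by zero to all polynomials of degree at most $n$. By positivity and the Cauchy--Schwarz inequality, the conditional value of~\eqref{eq:bilinear} is at most
\begin{equation}\label{eq:CS}
p^{3b+20}\Bigl(\E_{y,y'\in\cV}\bigl|\E_{w\in\cW}K(\Gamma\,y\cdot w)\overline{K(\Gamma\,y'\cdot w)}\bigr|\Bigr)^{1/2}
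\end{equation}
in absolute value.

\underline{Step 3: Passing to cells.}
From now on subscripts denote coordinates. Regard
\[
\Delta_1=y_1y_2'-y_2y_1',\qquad\Delta_2=y_3y_4'-y_4y_3'
\]
as binary forms of degrees $n_1+n_2$ and $n_3+n_4$. Suppose that both are non-zero, and that their greatest common divisor $G$ has degree at most $d/2$.

Shift $w$ by $(h_1y_2',-h_1y_1',h_2y_4',-h_2y_3')$, where $h_1,h_2$ are forms of degrees $n_3+n_4$ and $n_1+n_2$. This preserves $y'\cdot w$ and adds $h_1\Delta_1+h_2\Delta_2$ to $y\cdot w$. By B\'ezout's identity for coprime forms, the increment runs uniformly over the multiples of $G$ of degree $n'$.

Thus $\Gamma\,y\cdot w$ runs over a residue class modulo the form $\Gamma G$, which has degree at most $d$. Such a class prescribes a residue modulo a polynomial of degree at most $d$, and at most $d$ leading coefficients. Its monic members of degree $n$ form a disjoint union of cells, possibly empty. So the average over $w$ in~\eqref{eq:CS} is at most $2^{-d}$ in absolute value.

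\underline{Step 4: The exceptional pairs.}
The forms $\Delta_1,\Delta_2$ are independent. Let $M$ be a non-zero form of degree $j\le n/5$. All coordinates of $y,y'$ are uniform modulo $M$. Given $M_0=\gcd(y_1,y_2,M)$, the form $\Delta_1$ is uniform among the multiples of $M_0$ modulo $M$. Up to scalars there are at most $2p^i$ forms of degree $i$, so
\[
\PP(M\mid\Delta_1)\le\sum_{M_0\mid M}p^{-2\deg M_0}p^{\deg M_0-j}\le2(j+1)p^{-j}.
\]
The same holds for $\Delta_2$. Hence a common divisor with degree in $(d/2,n/5]$ exists with probability $O(n^2p^{-d/2})$.

In the remaining exceptional cases, some $\Delta_i$ vanishes or there is a common irreducible factor of degree exceeding $n/10$. A non-zero $\Delta_2$ has at most ten such factors. Each divides $\Delta_1$ with probability at most $2p^{-n/10}$, since either it divides $y_1$ or it determines the residue of $y_2'$. The same bound holds for $\PP(\Delta_i=0)$.

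Therefore~\eqref{eq:CS} is $O(np^{3b+20}2^{-d/4})$. Since $9/20>3/7$, the lemma follows.
\end{proof}

\subsection{Amplification via block shifts}\label{sec:amp}
Let $I_0=\{1,\ldots,\ell\}$. Choose disjoint sets $I_1,\ldots,I_r\subseteq\{\ell+1,\ldots,2\ell\}$ of cardinality $s=\lceil3\sqrt{\log n}\rceil$, where $r=\lfloor\ell/s\rfloor$.

For $A\in M_n(\F_p)$ and $1\le j\le r$, replace the blocks $I_0\times I_0$ and $I_j\times I_j$ of $A$ by independent random blocks, and let $K_j(A)$ be the resulting mean value of $K$. For random $A$ we have $\fS(K)=\E K_1(A)$. Theorem~\ref{thm:main} is therefore a consequence of the following estimate.

\begin{lemma}\label{lm:amp}
If $K$ is balanced and $A$ is random, then
\[
\PP\bigl(|K_1(A)|>n^{-2}\bigr)\ll n^{-1/10}.
\]
\end{lemma}

\begin{proof}
Let $Z(A)$ be the number of $j$ with $|K_j(A)|>n^{-2}$. We show below that
\begin{equation}\label{eq:mgf}
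\log\E\exp(\ell^2Z(B)/4)\ll\ell^2L
\end{equation}
for uniform $B$. Take $k$ as in Lemma~\ref{lm:entropy}. The function $Z$ is invariant under conjugation by $1_k\oplus\GL_{n-k}(\F_p)$. So~\eqref{eq:Gibbs}, \eqref{eq:mgf} and Lemma~\ref{lm:entropy} give $\E Z(A)\ll L^2$. By symmetry in $j$, the required probability is $O(L^2/r)=O(n^{-1/10})$.

\underline{Step 1: Making the shifts independent.}
Let $X$ and $Y$ be matrices of sizes $n\times k$ and $k\times n$. Write $X_j$ for the columns of $X$, and $Y_j$ for the rows of $Y$, with indices in $I_j$. For $a\in M_k(\F_p)$, let $\delta_j$ be a random $I_j\times I_j$ block minus the corresponding block of $a$. Put
\[
\Psi(B)=\E_{\delta_0}K(B+X_0\delta_0Y_0).
\]
Let $Z_a(B,X,Y)$ be the number of $j\in\{1,\ldots,r\}$ with
\begin{equation}\label{eq:event}
\bigl|\E_{\delta_j}\Psi(B+X_j\delta_jY_j)\bigr|>n^{-2}.
\end{equation}

If $a$ is the top left block of $B$ and $E=(e_1,\ldots,e_k)$, then
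\[
Z(B)=Z_a(gBg^{-1},gE,E^tg^{-1})
\]
for every $g\in\GL_n(\F_p)$. Take $g$ uniform. Then $gBg^{-1}$ is uniform and independent of $(gE,E^tg^{-1})$. The latter pair is uniform on the set $YX=1_k$, which has density at least $p^{-k^2}/4$. Summing over $a$, we find that
\[
\E\exp(\ell^2Z(B)/4)\le4p^{2k^2}\max_a\E\exp(\ell^2Z_a(B,X,Y)/4),
\]
where $B,X,Y$ on the right are uniform and independent.

\underline{Step 2: The second moment.}
Fix $a$. Given $(B,X_0,Y_0)$, the $r$ events~\eqref{eq:event} are independent. Let $\rho_j$ be their conditional probabilities. Since $\PP(\delta_j=0)\le2^{-s^2}\le n^{-6}$, Markov's inequality gives
\[
\rho_j\le4n^4\,\E_{\delta_j}1_{\delta_j\ne0}\,\E_{X_j,Y_j}|\Psi(B+X_j\delta_jY_j)|^2.
\]
Expand the square, with an independent copy $\delta_0'$ of $\delta_0$. By Odlyzko's observation,
\[
\PP(\rk(\delta_0-\delta_0')\le2)\le\ell^22^{-(\ell-2)^2}\le e^{-\ell^2/2}.
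\]
Let $\varepsilon_j$ be the contribution of the other pairs $(\delta_0,\delta_0')$, with the average over $(X_j,Y_j)$ replaced by its absolute value. Thus $\rho_j\le4n^4(e^{-\ell^2/2}+\varepsilon_j)$.

For fixed $\delta_0,\delta_0',\delta_j$, apply Lemma~\ref{lm:corr} to the uniform matrix $B+X_0\delta_0'Y_0$, with $C=X_0(\delta_0-\delta_0')Y_0$ and $C'=X_j\delta_jY_j$. This shows that $\E\varepsilon_j\le e^{-\ell^3}$. Outside an event of probability at most $re^{\ell^2/2-\ell^3}$, we therefore have $e^{\ell^2/4}\rho_j\le1$ for all $j$. Consequently
\[
\E\exp(\ell^2Z_a/4)\le2^r+r\exp(r\ell^2/4+\ell^2/2-\ell^3)\le2^r+1.
\]
This proves~\eqref{eq:mgf}, and completes the proof of the lemma and of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Deriving Corollary~\ref{cor:disc}}
By Pellet's formula, the Legendre symbol of $\Disc(f)$ equals $(-1)^n\mu(f)$. So we have to check that $\mu$ is balanced.

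On a cell modulo $M$, the polynomial $M_0=\gcd(f,M)$ is constant. If $f=M_0f'$ is square-free, then $f'$ is coprime to $M$. The sum of $\mu$ over the cell is thus a combination of at most $p^{2d}$ sums $\sum\mu(f')\omega(f')$, with Hayes characters $\omega$ and coefficients bounded by $1$. Each of these is a coefficient of the reciprocal of an $L$-function, and is $O(p(n+1)^{2d}p^{n/2})$. A cell has at least $p^{n-2d}$ elements, and the claim follows.

\section{Proof of Theorems~\ref{thm:count} and~\ref{thm:TV}}

\subsection{A model for irreducible and primitive polynomials}
We treat both counts together. In the first case, $\cG$ is the set of monic irreducible polynomials of degree $n$, and $\varrho=\phi=1$. In the second case, $\cG$ is the set of primitive ones and $\varrho=\varphi(p^n-1)/(p^n-1)$. Here $\phi(f)$ equals $(p-1)/\varphi(p-1)$ if $(-1)^nf(0)$ is a primitive root modulo $p$, and $0$ otherwise. In both cases $\varrho\phi\le1$ and $\varrho\gg1/\log n$.

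\begin{lemma}\label{lm:model}
The function $K=1_\cG-\varrho\phi R_d/(n\Pi_d)$ is balanced.
\end{lemma}

\begin{proof}
Clearly $|K|\le1$. After subdividing a cell, it suffices to consider a class $\cC$ of the same shape, with $T\mid M$, $\deg M\le d+1$ and all prime factors of $M$ of degree at most $d$. Then $\phi$ is constant on $\cC$. If the residue is not coprime to $M$, then $K$ vanishes on $\cC$. Otherwise~\eqref{eq:Brun}, with $r=d$ and $\varepsilon=0$, shows that the mean of $R_d$ on $\cC$ is
\begin{equation}\label{eq:meanR}
\Pi_d|M|/\varphi(M)+O(4^{-d}).
\end{equation}

For $x\in\F_{p^n}^*$, let $f_x$ be its characteristic polynomial over $\F_p$. The indicator function of the generators is
\[
\varrho\sum_{j\mid p^n-1}\frac{\mu(j)}{\varphi(j)}\sum_{\operatorname{ord}\psi=j}\psi(x).
\]
The characters with $j\mid p-1$ factor through the norm, and contribute $\varrho\phi(f_x)$.

Let $\psi$ be any other character, and let $\omega$ be a Hayes character modulo $M$. Then $F\mapsto\psi(F(0))\omega(\operatorname{Norm}F)$ is a Hayes character over $\F_{p^n}$. It is non-trivial, because it is not invariant under the Frobenius automorphism. So~\eqref{eq:Weil}, in degree one, gives
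\[
\sum_x\psi(x)\omega(f_x)\ll dp^{n/2}.
\]
The same bound holds for trivial $\psi$ and non-trivial $\omega$, by~\eqref{eq:Weil} over $\F_p$.

We detect the condition $f_x\in\cC$ by the characters $\omega$, use the divisor bound for $p^n-1$, and discard the $O(p^{n/2})$ elements of proper subfields. In both cases we obtain
\[
n\,\sharp(\cG\cap\cC)=\varrho\phi\frac{p^{n-d}}{\varphi(M)}+O(p^{3n/5}).
\]
As $\sharp\cC=p^{n-d}/|M|$, comparison with~\eqref{eq:meanR} completes the proof.
\end{proof}

\subsection{Deriving Theorem~\ref{thm:count}}
The main term has size about $1/n$, so we use Lemma~\ref{lm:amp} in place of Theorem~\ref{thm:main}. Let $K$ be as in Lemma~\ref{lm:model}. The Cauchy--Schwarz inequality gives
\[
\fS(K)\ll n^{-2}+n^{-1/20}\bigl(\E|K_1(A)|^2\bigr)^{1/2}.
\]
The entries resampled in Lemma~\ref{lm:sieve}(ii) lie in $I_0\times I_0$, and averaging over further entries can only decrease the mean square. Since $|K|\le R_{z_0}+R_d/(n\Pi_d)$, that lemma yields
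\[
\E|K_1(A)|^2\ll z_0^{-2}\log n+(nd\Pi_d)^{-2}\log n\ll n^{-48/25}(\log n)^3.
\]
Hence
\begin{equation}\label{eq:error}
\fS(K)\ll n^{-101/100}(\log n)^{3/2}\ll\varrho\,n^{-1-1/200}.
\end{equation}

It remains to evaluate the model. As $\phi$ may be large, we note first that $R_d(f_A)=0$ when $0<\fc(A)\le d$. By Lemmas~\ref{lm:regular} and~\ref{lm:gcd}, the exceptional event in Lemma~\ref{lm:sieve}(i) therefore contributes $O(n^{-10})$ to $\fS(\phi R_d)$. Outside that event, condition on the last $n-1$ rows and on $f_A(0)$, and apply~\eqref{eq:Brun} with $r=\lceil20\log n\rceil$. For each $a\in\F_p^*$ we find
\[
\PP\bigl(f_A(0)=a,\ R_d(f_A)=1\bigr)=\frac{\Pi_d+O(n^{-10})}{p-1}.
\]
The mean of $\phi$ over the non-zero constant terms is $1$. Thus
\[
\fS(\phi R_d)=\Pi_d\bigl(1+O(p^{-1}+n^{-9})\bigr).
\]
Together with~\eqref{eq:error}, this proves Theorem~\ref{thm:count}.

\subsection{Deriving Theorem~\ref{thm:TV}}
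In each case, let $K$ be a function of the statistic in question, with $|K|\le1/2$. We construct a conditional mean $K^\sharp$ of $K$ such that $K-K^\sharp$ is balanced and
\begin{equation}\label{eq:sharp}
\fS(K^\sharp)=\E K(f)+O(p^{-1}+n^{-9}).
\end{equation}
The result then follows from Theorem~\ref{thm:main}.

For~(i), write $f=Qf'$, where $Q$ collects the prime factors of degree at most $d$. Let $K^\sharp$ be the conditional mean of $K$ given $Q$. By Rankin's trick,
\begin{equation}\label{eq:Rankin}
\sum_{\deg Q>x}|Q|^{-1}\le e^{-x/d}\prod_{\deg P\le d}\bigl(1-e^{(\deg P)/d}|P|^{-1}\bigr)^{-1}\ll d^3e^{-x/d}.
\end{equation}
So the polynomials with $\deg Q>n/2$ contribute $O(p^{2d}d^3e^{-n/(2d)})=O(4^{-d})$ to the mean of $K-K^\sharp$ over a cell.

Now fix $Q$ with $\deg Q\le n/2$. Membership of $Qf'$ in the cell is detected by at most $p^{2d}$ Hayes characters $\omega(f')$, with coefficients bounded by $1$. The trivial character contributes zero to the sum of $K-K^\sharp$. For non-trivial $\omega$ and $j>d$, we have
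\[
\Bigl|\sum_{\deg P=j}\omega(P)^i\Bigr|\le(2p^{j/2})^i,
\]
by~\eqref{eq:Weil} for $i=1$ and trivially for $i\ge2$. By Newton's identities, the sum of $\omega(f')$ over the $f'$ of a given type is then at most $2^{n/d}p^{(n-\deg Q)/2}$ in absolute value. There are at most $n^{n/d}$ such types. Summing over them and over $Q$, we get a contribution $O(p^{4d-n/4}(2n)^{n/d})$ to the mean. Hence $K-K^\sharp$ is balanced.

Outside the exceptional event of Lemma~\ref{lm:sieve}(i), formula~\eqref{eq:Brun} shows that each $Q$ with $\deg Q\le h/4$ arises from $f_A$ with conditional probability $(\Pi_d+O(n^{-10}))/|Q|$. The same is true for $f$. Since $\sum_Q|Q|^{-1}=1/\Pi_d\ll d$, we deduce~\eqref{eq:sharp} from~\eqref{eq:Rankin}.

For~(ii), the function $K$ depends only on $f$ modulo $T^{n-2d}$. Let $K^\sharp$ be its conditional mean given $f$ modulo $T^d$. Then~\eqref{eq:sharp} follows from Lemma~\ref{lm:sieve}(i). Every cell is a disjoint union of sets
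\[
\{f_0+T^dM'F:\ \deg F<n-2d-\deg M'\},
\]
with $T\nmid M'$ and $\deg M'\le d$. Modulo $T^{n-2d}$, such a set covers uniformly the residues congruent to $f_0$ modulo $T^d$. So $K-K^\sharp$ has mean zero on every cell. This completes the proof.

\section{Comments}

Some relation between $n$ and $p$ is necessary in Theorem~\ref{thm:count}. For fixed $n\ge2$, infinitely many primes split completely in all the fields generated by eigenvalues of matrices in $M_n(\{0,1\})$. For these primes $\cI_n(\{0,1\},p)$ is empty.

We have not optimised the exponent $50$ in~\eqref{eq:cond}. It seems natural to expect that $n\ge C\log p$ suffices, with an absolute constant $C$, but our method falls short of this. The gain $\gamma$ in Lemma~\ref{lm:Young} cannot exceed $O(1/\log p)$ when the noise takes two values, and already the recursion in Lemma~\ref{lm:entropy} then requires $n$ to be larger than $(\log p)^2$.

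The argument makes no use of the size or the structure of $\cS$. For fixed $n$ and $N$ a small power of $p$, which is the range of~\cite{FSX,GR}, it gives no information.

\end{document}
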